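\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thmA}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\sS}{\mathsf S}
\newcommand{\sL}{\mathsf L}
\newcommand{\sM}{\mathsf M}
\newcommand{\DF}{\mathrm{DF}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}

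\begin{document}

\title[Weighted K-stability of projective bundles]{Weighted K-stability of admissible projective bundles and low-dimensional counterexamples to the Yau--Tian--Donaldson conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Apostolov, Maschler and T{\o}nnesen-Friedman attached a function $F$ on $[-1,1]$ to each weighted extremal problem on an admissible projective bundle, and showed that it governs stability along one family of test configurations. We prove that it governs all normal test configurations compatible with the circle action: relative weighted K-stability holds exactly when $F$ is positive at the rational points of $(-1,1)$. We then pass to blow-ups of such bundles. We find a relatively K-polystable surface with no extremal metric, and a surface on which the Einstein--Maxwell version of the Yau--Tian--Donaldson conjecture fails. In every dimension $m\ge3$ we find a polarized manifold which is K-polystable, with no equivariance assumption, and has no K\"ahler metric of constant scalar curvature. The previously known counterexample, due to J.~Liu, has dimension five.
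\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation and Background}
In Donaldson's formulation \cite{Don}, the Yau--Tian--Donaldson (YTD) conjecture asserts that a polarized manifold $(M,L)$ of dimension $m$ has a constant scalar curvature K\"ahler (CSCK) metric in $2\pi c_1(L)$ if and only if it is K-polystable. Sz\'ekelyhidi \cite{Sze} proposed the analogous statement for extremal metrics and relative K-polystability. There is also a weighted version. For a positive Killing potential $f$ and $p\in\R$, put
\[
Scal_{f,p}(g)=f^2Scal(g)-2(p-1)f\Delta_gf-p(p-1)|df|_g^2 .
\]
The metric $g$ is called $(f,p)$-CSCK if this function is constant, and $(f,p)$-extremal if it is a Killing potential. For $p=2m$ the first condition means that $f^{-2}g$ is an Einstein--Maxwell metric. The corresponding algebraic notion, $(\hat\beta,p)$-K-stability, comes from \cite{AM,AMT}. Here $\hat\beta$ is the lift to $L$ of the action generated by $f$, and ``stable'' allows product test configurations to have zero invariant.

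Apostolov, Maschler and T{\o}nnesen-Friedman \cite{AMT} studied this problem on the admissible manifolds $M=P(E_0\oplus E_\infty)\to S$ of \cite{ACGT}, with $S$ a CSCK base. They take $f=z+a$, where $z:M\to[-1,1]$ is the momentum map of the fibrewise circle action and $a>1$. To an admissible class $\Omega$ they attach an explicit function $F_{\Omega,a,p}$, whose positivity on $(-1,1)$ produces a $(z+a,p)$-extremal metric. Its values at rational points are, up to positive factors, the relative weighted Donaldson--Futaki invariants of the degenerations to the normal cone of the infinity section. Their YTD type correspondence \cite[Theorems 3 and 4]{AMT} is formulated for these \emph{admissible} test configurations only.

Much is now known about existence. Weighted extremal metrics imply coercivity, and stability on smooth test configurations \cite{AJL}. Existence has been characterized by uniform or completed notions of stability \cite{BJ,DZ,Tru}, for arbitrary weights in \cite{JP}; see \cite{JY} for projective bundles over a curve. These results do not decide when the original, non-uniform condition holds. It was observed in \cite{ACGT} that the extremal polynomial of an admissible fourfold can be nonnegative with an irrational double zero, so that there is no extremal metric although no admissible test configuration destabilizes. Whether some other test configuration does was left open. Recently Liu \cite{Liu} showed that a particular $\PP^1$-bundle over a product of four curves, built on the same principle, is K-polystable and has no CSCK metric; see also \cite{TZ}. We know of no earlier counterexample of dimension less than five.

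\subsection{Main Results}
Our first result removes the restriction to admissible test configurations from \cite{AMT}.

\begin{thmA}[see Theorem~\ref{t:adm}]\label{A}
Let $M$ be an admissible manifold over a CSCK base, $L$ an admissible polarization with class $\Omega$, $a>1$ and $p\in\R$. The $(\hat\beta_a,p)$-Donaldson--Futaki invariant is defined for every normal $\hat\beta_a$-compatible test configuration. With respect to all of these,
\begin{itemize}
\item $(M,L)$ is relative $(\hat\beta_a,p)$-K-semistable if and only if $F_{\Omega,a,p}\ge0$ on $(-1,1)$;
\item $(M,L)$ is relative $(\hat\beta_a,p)$-K-stable if and only if $F_{\Omega,a,p}>0$ on $(-1,1)\cap\Q$.
\end{itemize}
The non-relative notions are obtained by also requiring the $(z+a,p)$-Futaki invariant to vanish.
\end{thmA}

The theorem holds in fact for arbitrary positive weights. A weighted extremal metric exists if and only if $F_{\Omega,a,p}>0$ on $(-1,1)$, by \cite{AMT,AJL}. Hence the relative YTD correspondence fails on an admissible manifold exactly when $F_{\Omega,a,p}$ has zeros in $(-1,1)$, is nonnegative, and all these zeros are irrational. In particular, the fourfolds of \cite[Example 1]{ACGT} are relatively K-polystable. On the other hand, Theorem~\ref{A} and \cite[Theorem 4]{AMT} show that on a ruled surface $P(\cO\oplus E)$ as in that theorem, $(\hat\beta_a,4)$-K-stability is equivalent to the existence of a $(z+a,4)$-CSCK metric. This does not survive blowing up.

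\begin{thmA}[see Theorem~\ref{t:surf}]\label{B}
There are smooth polarized blow-ups $(M,L)$ of ruled surfaces, with a $\C^*$-action $\hat\beta$ whose momentum map $f$ is positive, of each of the following kinds.
\begin{enumerate}
\item[(i)] $(M,L)$ is relatively K-polystable, and $2\pi c_1(L)$ contains no extremal metric.
\item[(ii)] $(M,L)$ is $(\hat\beta,4)$-K-stable, and $2\pi c_1(L)$ contains no invariant K\"ahler metric $g$ for which $f^{-2}g$ is Einstein--Maxwell.
\end{enumerate}
\end{thmA}

For the CSCK problem one has to consider test configurations with no symmetry at all.

\begin{thmA}[see Theorem~\ref{t:csck}]\label{C}
For every $m\ge3$ there is a smooth polarized $m$-fold which is K-polystable with respect to all normal ample test configurations, of all exponents, and whose polarization contains no extremal metric, hence no CSCK metric.
\end{thmA}

The threefold is explicit. It is a $\PP^1$-bundle over the product of any curve of genus $127$ with any elliptic curve, blown up along $124$ disjoint elliptic curves. Theorems~\ref{B} and~\ref{C} show that the relative YTD conjecture fails in every dimension $m\ge2$, which is the whole possible range. For the CSCK conjecture they leave one dimension undecided, $m=2$. We do not settle that case; Remark~\ref{r:two} explains why our construction cannot reach it.

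The irrational double zero is the mechanism of \cite{ACGT}. What is new in the examples is the use of blow-ups, which make $F$ only piecewise polynomial and so leave room for such a zero in low dimension. The stability proofs rest on an exact formula for the invariant of an equivariant test configuration (Proposition~\ref{p:slice}), and on a second order estimate valid for arbitrary filtrations (Proposition~\ref{p:est}).

Several ideas are borrowed. Describing torus actions by families of divisors is due to Altmann--Hausen \cite{AH} and Ilten--S\"u{\ss} \cite{IS}, and Proposition~\ref{p:slice} extends Donaldson's toric formula \cite{Don}. Proposition~\ref{p:est} combines H.~Chen's iterated Harder--Narasimhan filtrations \cite{Chen}, Xiao's method \cite{Xiao}, and the concave transforms of \cite{BC,WN}. Specializing a filtration by a torus action goes back to \cite{CS}. In Section~\ref{s:eq} we follow Liu's strategy of comparing the two opposite specializations with a product, although no result of \cite{Liu} is used.

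\subsection{Structure of the paper}
Section~\ref{s:setup} introduces the manifolds, computes their weighted Donaldson--Futaki invariants, and records an obstruction to existence. Theorems~\ref{A}, \ref{B} and~\ref{C} are proved in Sections~\ref{s:adm}, \ref{s:surf} and~\ref{s:csck}, respectively.

\section{$\C^*$-manifolds and their test configurations}\label{s:setup}

\subsection{The weighted Donaldson--Futaki invariant}
Put $R_k=H^0(M,L^k)$ and $R=\bigoplus_kR_k$. Throughout, $k$ runs over the multiples of a sufficiently divisible integer $r$, which we enlarge when convenient; so $L$ may be a $\Q$-line bundle. Test configurations $(\cX,\cL)\to\A^1$ are normal and relatively ample. Such a configuration is determined by the multiplicative $\Z$-filtration
\[
\cF^\lambda R_k=\{s\in R_k: t^{-\lambda}s\text{ extends over }\cX\};
\]
see \cite{WN,BHJ}. The Rees algebra $\cR=\bigoplus t^{-\lambda}\cF^\lambda R_k$ is normal and finitely generated, and the central fibre is $\operatorname{Proj}\gr\cF$. A change of linearization adds a constant multiple of $k$ to all weights $\lambda$.

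A $\C^*$-action $\beta$ on $(M,L)$ gives a weight decomposition $R_k=\bigoplus_jR_{k,j}$, where $j/k$ lies in the momentum interval $I=[z_-,z_+]$. The test configuration is \emph{compatible} if every $\cF^\lambda R_k$ is graded by $j$. In that case set
\[
N(k,j)=\dim R_{k,j},\qquad W(k,j)=\sum_\lambda\lambda\dim\gr^\lambda R_{k,j}.
\]
For our manifolds we shall prove that, for every smooth function $f$ on $I$,
\begin{equation}\label{exp}
\sum_jf(j/k)W(k,j)=b_0(f)k^{m+1}+b_1(f)k^m+O(k^{m-1}).
\end{equation}
Given smooth functions $v>0$ and $w$, define
\begin{equation}\label{DF}
\DF_{v,w}=\tfrac14b_0(w)-b_1(v).
\end{equation}
Given a further weight $u>0$, we always take $w=(A_1z+A_2)u$, where $A_1,A_2$ are such that $\DF_{v,w}$ vanishes on the product configurations with weights $k$ and $j$ on $R_{k,j}$. We call $(M,L)$ \emph{$(v,w)$-K-semistable} if $\DF_{v,w}\ge0$ on all compatible test configurations, and \emph{$(v,w)$-K-stable} if moreover equality holds only for products. In the semistable case all compatible products have zero invariant, since reversing the action changes its sign.

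In the notation of \cite[\S2.5]{AMT}, the operators $A_k$ and $B_k$ have eigenvalues $-\lambda$ and $j+ak$. Take
\begin{equation}\label{weights}
v=(z+a)^{1-p},\qquad u=(z+a)^{-1-p}.
\end{equation}
Then the $(\hat\beta_a,p)$-invariant of \cite{AMT} is $\DF_{v,cu}$, where the constant $c$ makes it independent of the linearization. Thus it equals $\DF_{v,w}$ if $A_1=0$, whereas if $A_1\ne0$ it is negative on a product configuration. Suppose that the extremal vector field of a maximal torus is proportional to the generator of $\beta$, as it is in all our examples (for admissible manifolds see \cite[Lemma 2.4]{AMT}). Then the relative invariant has the form $b_0((c_1z+c_2)u)-b_1(v)$ and vanishes on the two products above, so it equals $\DF_{v,w}$. For $u=v=1$ we obtain in the same way a positive multiple of Sz\'ekelyhidi's relative invariant.

\subsection{Manifolds with a constant quotient}\label{s:quot}
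We assume from now on that there are a smooth projective variety $Y$ of dimension $n=m-1$ and divisors $L_z=\sum_P\Psi_P(z)P$ on $Y$, for $z\in I$, such that
\begin{equation}\label{Rkj}
R_{k,j}=H^0\big(Y,\lfloor kL_{j/k}\rfloor\big)\subset\C(Y),
\end{equation}
compatibly with multiplication. The finitely many nonzero $\Psi_P$ are concave and piecewise affine with rational coefficients. For rational $z$, the divisor $L_z$ is semiample, and it is ample if $z\ne z_\pm$. Let $q_P(z)$ be the denominator of the slope $\Psi_P'(z)$, and put
\[
B_z=\sum_P\Big(1-\frac1{q_P(z)}\Big)P,\qquad V(z)=\frac{L_z^n}{n!},\qquad U(z)=-\frac{(K_Y+B_z)\cdot L_z^{n-1}}{(n-1)!}.
\]
The \emph{profile} is the function $G\in C^1(I)$ with
\begin{equation}\label{G}
G''=2vU-wV,\qquad G(z_\pm)=0,\qquad G'(z_\pm)=\mp2(vV)(z_\pm).
\end{equation}
Integration by parts gives, for every continuous function $e$ which is piecewise smooth or concave,
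\begin{equation}\label{parts}
\int_I(wV-2vU)e\,dz-2\sum_\pm(vVe)(z_\pm)=-\int_{(z_-,z_+)} G\,e'',
\end{equation}
where $e''$ is understood as a measure. The problem \eqref{G} is solvable if and only if the left side of \eqref{parts} vanishes for $e=1$ and $e=z$. These two conditions determine $A_1,A_2$ uniquely. By \eqref{Nexp} below, they are the conditions that we imposed on $w$.

\begin{ex}\label{e:adm}
Let $M=P(E_0\oplus E_\infty)\to S$ be admissible. We use the notation of \cite[\S2]{AMT}, and scale $L$ so that $\Omega=2\pi c_1(L)$. Blowing up the zero and infinity sections gives a $\PP^1$-bundle over $Y=P(E_0)\times_SP(E_\infty)$. Hence \eqref{Rkj} holds with $I=[-1,1]$ and with $L_z$ affine in $z$ with integral slope. The class $2\pi c_1(L_z)$ contains
\[
\omega_z=\sum_{b\in\hat{\mathcal A}}(z+1/x_b)\,\omega_b .
\]
For $|z|<1$ this is a local product of CSCK metrics. Thus \emph{$\omega_z$ is CSCK, and its normalized volume form does not depend on $z$}. For some constant $c>0$ we have $V=c\,p_c$ and $U=c\,p_c\sum_bd_bs_bx_b/(1+x_bz)$. For the weights \eqref{weights}, problem \eqref{G} is therefore the one solved in \cite[\S2.3]{AMT}, and
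\[
G=c\,(z+a)^{1-p}F_{\Omega,a,p}.
\]
\end{ex}

\begin{ex}\label{e:blow}
Let $Y=C\times C_2\times\dots\times C_n$, where $C$ is a curve of positive genus and the $C_i$ are elliptic. We identify a point $P\in C$ with its inverse image in $Y$. An affine family $L_z$ with integral slope describes a split $\PP^1$-bundle over $Y$. It has two invariant sections $D_\pm$, and the elements of $R_{k,j}$ vanish to order $|kz_\pm-j|$ along $D_\pm$.

Blow up the intersection of $D_+$ with the divisor lying over $P$, and subtract $z_+-c$ times the exceptional divisor from the polarization, where $z_-<c<z_+$. This imposes vanishing of order $j-kc$ along $P$ on $R_{k,j}$, so it adds to $\Psi_P$ the term
\begin{equation}\label{type1}
-(z-c)_+ .
\end{equation}
We may further blow up the intersection of the exceptional divisor with the proper transform of the divisor over $P$, and impose the additional condition $2\ord_P\ge j-kc_1$. If $z_-<c_1<c_2<z_+$ and $c=(c_1+c_2)/2$, the added term becomes
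\begin{equation}\label{type2}
-\tfrac12(z-c_1)_+-\tfrac12(z-c_2)_+ .
\end{equation}
The same operations on $D_-$ give the mirror images of \eqref{type1} and \eqref{type2}. Performing them over finitely many distinct points, we obtain a smooth variety $M$ and a $\Q$-line bundle $L$ satisfying \eqref{Rkj}.

Suppose that $L_z$ is ample for all $z\in I$. Then $L$ is ample on each component of the fixed locus. It also has positive degree on the closures of the nontrivial orbits, which fall into finitely many numerical classes. These conditions are open, and they imply nefness because every curve is equivalent to an effective invariant cycle. So $L$ is ample.

A torus acting on $M$ acts trivially on $Y$, and so has orbits of dimension at most one. Hence $\beta$ is a maximal torus. The circle acts freely on any level set of $z$ near which all the $\Psi_P$ are affine with integral slope.
\end{ex}

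\subsection{The invariant of a compatible test configuration}
We need a form of Riemann--Roch which is uniform in $j$. Braces denote fractional parts.

\begin{lemma}\label{l:RR}
Let $Z$ be smooth and projective of dimension $d$. Let $D_z$, $z\in[z',z'']$, be an affine family of divisors with rational coefficients and endpoints, semiample at the endpoints and big in between. For $z=j/k\in[z',z'']$,
\[
h^0(\lfloor kD_z\rfloor)=k^d\frac{D_z^d}{d!}-k^{d-1}\frac{(\frac12K_Z+\{kD_z\})\cdot D_z^{d-1}}{(d-1)!}+O(k^{d-2})
\]
uniformly in $j$, except for a bounded number of $j$ for each $k$. For these the error is $O(k^{d-1})$.
\end{lemma}

\begin{proof}
Choose $k_0$ so that $k_0z',k_0z''\in\Z$ and so that $D'=k_0D_{z'}$ and $D''=k_0D_{z''}$ are integral and base point free. Then $\lfloor kD_z\rfloor=aD'+bD''+B$, with integers $a,b\ge0$ and with $B$ in a finite set. Let $\pi:Z\to Z'$ be the birational contraction onto a normal variety defined by $D'+D''$. Both $D'$ and $D''$ descend to nef line bundles on $Z'$, and their sum is ample.

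By Fujita's vanishing theorem \cite[Theorem 1.4.35]{Laz}, there is $a_0$ such that for $a,b\ge a_0$ our $h^0$ is the Euler characteristic of $\pi_*\cO(B)\otimes\cO(aD'+bD'')$. The higher direct images of $\cO(B)$ are supported in codimension at least two. So this number differs from $\chi(Z,aD'+bD''+B)$ by $O(k^{d-2})$, and Riemann--Roch applies. For the boundedly many remaining $j$, add $a_0(D'+D'')$; this changes $h^0$ by $O(k^{d-1})$.
\end{proof}

If $\psi$ is a rational affine function whose slope has denominator $q$, then $\{k\psi(j/k)\}$ is periodic in $j$ with mean $\frac12(1-1/q)$. Lemma~\ref{l:RR} and the trapezoidal rule therefore give
\begin{equation}\label{Nexp}
\sum_jf(j/k)N(k,j)=k^m\int_IfV+\frac{k^{m-1}}2\Big(\int_IfU+\sum_\pm(fV)(z_\pm)\Big)+O(k^{m-2}).
\end{equation}

Now fix a compatible test configuration. We may assume that $\cR$ is generated over $\C[t]$ in degree $r$, that $\cF^1R_r=R_r$, and that the endpoints of $I$ and the break points of the $\Psi_P$ lie in $\frac1r\Z$. We call the points of $I\cap\frac1r\Z$ \emph{nodes}.

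\begin{lemma}\label{l:model}
There are a smooth projective variety $\cY$, a $\C^*$-equivariant birational morphism $\varpi:\cY\to Y\times\PP^1$ which is an isomorphism away from $t=0$, and divisors $\cL_z=\sum_E\psi_E(z)E$ on $\cY$ with the following properties.
\begin{enumerate}
\item[(i)] Each $\psi_E$ is concave, and is affine with rational coefficients between consecutive nodes.
\item[(ii)] $\cL_z-\varpi^*L_z$ is supported on the central fibre $\cY_0$. For rational $z$, the divisor $\cL_z$ is semiample, and it is big if $z\neq z_\pm$.
\item[(iii)] $\cR_{k,j}=H^0(\cY\setminus\cY_\infty,\lfloor k\cL_{j/k}\rfloor)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose generators $\sigma_i=t^{-\lambda_i}s_i\in\cR_{r,j_i}\subset\C(Y)(t)$. For a prime divisor $E$ over $Y\times\A^1$, let $\psi_E$ be the least concave function on $I$ whose graph lies above the points $(j_i/r,-\ord_E(\sigma_i)/r)$. It satisfies (i), and
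\[
-\ord_E\sigma\le k\psi_E(j/k)\quad\text{for }0\ne\sigma\in\cR_{k,j}.
\]
There is $k_0$, independent of $E$, such that at each node $z$ equality is attained in $\cR_{k_0,k_0z}$, by a monomial in at most two generators. We may suppose that the systems $|k_0L_z|$ at the nodes are free. Let $\cY$ be an equivariant resolution of the finitely many linear systems $\cR_{k_0,k_0z}$; their base loci lie over $t=0$. Define $\cL_z$ by summing over the prime divisors of $\cY$ other than $\cY_\infty$.

At a node, $\cR_{k_0,k_0z}$ generates $k_0\cL_z$ over $\A^1$. Taking products, we see that $\cR_{k,j}$ generates $k\cL_{j/k}$ over $\A^1$ once $(k,j)$ is replaced by a suitable multiple. In particular $\cL_z=\varpi^*L_z$ away from $\cY_0$. Since all $\lambda_i\ge1$, the generators are regular along $\cY_\infty$, and the subspace $R_{k,j}\subset\cR_{k,j}$ generates near $\cY_\infty$. So $\cL_z$ is semiample. Also $\cL_z\ge\varpi^*L_z+\frac1r\cY_0$, which gives bigness.

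The inclusion $\subset$ in (iii) is the displayed inequality. Conversely, let $\sigma$ be a section of $\lfloor k\cL_{j/k}\rfloor$ over $\A^1$. Some power of $\sigma$ is a section of a line bundle generated by elements of $\cR$, so $\sigma$ is integral over $\cR$. As $\sigma\in R_{k,j}[t,t^{-1}]$ and $\cR$ is normal, $\sigma\in\cR$.
\end{proof}

Let $q_E(z)$ be the denominator of $\psi_E'(z)$, and put $\Gamma_z=\sum_E(1-1/q_E(z))E$. Define
\[
e(z)=\frac{\cL_z^{n+1}}{(n+1)L_z^n},\qquad D(z)=\frac{(K_{\cY/\PP^1}+\Gamma_z)\cdot\cL_z^n}{n!}+U(z)e(z).
\]
The function $e$ is bounded, because $\cL_z$ lies between the nef divisors $\varpi^*L_z$ and $\varpi^*L_z+c\cY_0$ for some $c$. It is rational between nodes, so it is continuous and piecewise smooth on $I$.

\begin{prop}\label{p:slice}
The expansion \eqref{exp} holds, and
\begin{equation}\label{slice}
\DF_{v,w}=-\frac14\int G\,e''+\frac12\int_IvD\,dz .
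\end{equation}
\end{prop}

\begin{proof}
By Lemma~\ref{l:model}(iii),
\[
h^0(\cY,\lfloor k\cL_{j/k}\rfloor)=\sum_{\lambda\ge0}\dim\cF^\lambda R_{k,j}=W(k,j)+N(k,j).
\]
Apply Lemma~\ref{l:RR} between consecutive nodes, and write $K_\cY=K_{\cY/\PP^1}-2\cY_0$. The last term cancels the leading part of $N(k,j)$. Summing over $j$ as in \eqref{Nexp}, we get \eqref{exp} with
\[
b_0(f)=\int_IfVe,\qquad b_1(f)=\frac12\sum_\pm(fVe)(z_\pm)-\frac12\int_If\,(D-Ue).
\]
Now use \eqref{DF} and \eqref{parts}.
\end{proof}

For rational $\zeta\in(z_-,z_+)$, let $\cX_\zeta$ be the test configuration in which $R_{k,j}$ has weight $\min(j-k\zeta,0)$. Its central fibre is reduced and has two components, so it is not a product. It is equivariant under the whole centralizer of $\beta$. Here we can take $\cY=Y\times\PP^1$, and then $D=0$ and $e=\min(z-\zeta,0)$ up to a constant. Thus
\begin{equation}\label{crease}
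\DF_{v,w}(\cX_\zeta)=\tfrac14G(\zeta).
\end{equation}
In Example~\ref{e:adm} these are the admissible test configurations of \cite{AMT}.

\subsection{An obstruction}
We use the $(v,u)$-extremal metrics of Lahdili \cite{Lah}. They are the extremal metrics if $u=v=1$, and the $(z+a,p)$-extremal metrics for the weights \eqref{weights}. Any such metric is invariant under a maximal torus $\mathbb T$ of the reduced automorphism group \cite{Lah}. By \cite[Corollary 1]{AJL}, its existence implies that
\[
\mathrm{Fut}_{v,w}(\cX,[\tilde\omega])=-\int_{\cX}\big(Scal_v(\tilde\omega)-w\big)\frac{\tilde\omega^{m+1}}{(m+1)!}+8\pi\int_Mv\,\frac{\omega^m}{m!}
\]
is strictly positive for every non-product $\mathbb T$-equivariant K\"ahler test configuration with smooth compactified total space $\cX$ and reduced central fibre. Here $Scal_v$ is the weighted scalar curvature of \cite{Lah}.

\begin{prop}\label{p:obs}
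In Examples~\ref{e:adm} and~\ref{e:blow}, suppose that $G(z_0)\le0$ at an interior point $z_0$ such that the circle acts freely on $\{z=z_0\}$. Then $2\pi c_1(L)$ contains no $(v,u)$-extremal metric.
\end{prop}

\begin{proof}
The configuration $\cX_\zeta$ is the GIT quotient of $M\times\C^2$, with weights $(1,-1)$ on $\C^2$, at level $\zeta$. For $\zeta$ near $z_0$ the stable locus does not depend on $\zeta$, and the action on it is free. So the compactified total space is a fixed smooth variety $\cX$, and the polarization $\cL_\zeta$ depends affinely on $\zeta$. After adding a fixed multiple of a fibre, $\cL_\zeta$ is ample. By convexity, $2\pi c_1(\cL_\zeta)$ is then a K\"ahler class for all real $\zeta$ near $z_0$.

For rational $\zeta$, the weight $j$ part of $H^0(\cX,\cL_\zeta^k)$ has dimension $W(k,j)+N(k,j)$. The expansion of the weighted Bergman kernel \cite{Lah} reads
\[
\sum_jf(j/k)(W+N)(k,j)=\frac1{(2\pi)^{m+1}}\int_\cX\Big(k^{m+1}f+\frac{k^m}4Scal_f(\tilde\omega)\Big)\frac{\tilde\omega^{m+1}}{(m+1)!}+O(k^{m-1}).
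\]
Hence $\mathrm{Fut}_{v,w}=4(2\pi)^{m+1}\DF_{v,w}=(2\pi)^{m+1}G(\zeta)$, by \eqref{crease}. By continuity this also holds at $\zeta=z_0$, where it violates the strict positivity quoted above.
\end{proof}

\section{Weighted K-stability of admissible manifolds}\label{s:adm}

In this section $(M,L)$ is as in Example~\ref{e:adm}.

\begin{lemma}\label{l:conc}
For every compatible test configuration, the function $e$ is concave.
\end{lemma}

\begin{proof}
We recall some standard facts; see \cite{Ber,BBJ}. Let $\mathcal M$ be a semiample test configuration for $(Y,L_z)$, and put $s=-\log|t|^2$. A locally bounded, circle invariant, plurisubharmonic metric on $\mathcal M$ over the unit disc defines a ray of $\omega_z$-potentials $\varphi_s$. The normalized Monge--Amp\`ere energy $\mathbf E(\varphi_s)$ is convex in $s$, and its slope at infinity is
\[
e(\mathcal M)=\frac{\mathcal M^{n+1}}{(n+1)L_z^n}.
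\]
One such ray, the geodesic ray, has $\varphi_0=0$ and $\mathbf E(\varphi_s)=s\,e(\mathcal M)$. It is $C^1$ on $Y\times[0,\infty)$ by \cite{PS,CTW}. Finally,
\[
\int\varphi\,\mathrm{MA}(\varphi)\le\mathbf E(\varphi)\le\int\varphi\,\mathrm{MA}(0).
\]
So for a $C^1$ ray starting at $0$, the initial slope of $\mathbf E$ is $\int\dot\varphi_0\,d\mu$, where $\mu=\mathrm{MA}(0)$ is the normalized volume form of $\omega_z$. In our situation $\mu$ does not depend on $z$.

Let $z_1,z_2\in(-1,1)$ be rational, with midpoint $z$. Let $\varphi^1,\varphi^2$ be the geodesic rays of $\cL_{z_1},\cL_{z_2}$. Their average is a ray of $\omega_z$-potentials, coming from a locally bounded plurisubharmonic metric on $\mathcal M=\frac12(\cL_{z_1}+\cL_{z_2})$. By convexity of $\mathbf E$ along it,
\[
e(\mathcal M)\ge\frac12\int(\dot\varphi^1_0+\dot\varphi^2_0)\,d\mu=\frac12\big(e(z_1)+e(z_2)\big).
\]
The divisors $\cL_z$ and $\mathcal M$ are nef, and $\cL_z-\mathcal M$ is effective because the $\psi_E$ are concave. Hence $e(z)\ge e(\mathcal M)$. As $e$ is continuous, it is concave.
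\end{proof}

\begin{thm}\label{t:adm}
Let $u,v$ be arbitrary positive smooth weights. An admissible polarized manifold over a CSCK base is $(v,w)$-K-semistable if and only if $G\ge0$. It is $(v,w)$-K-stable if and only if $G>0$ on $(-1,1)\cap\Q$.
\end{thm}

\begin{proof}
The conditions are necessary by \eqref{crease}. Assume that $G\ge0$, and consider a compatible test configuration. For rational $z\in(-1,1)$, let $\cY_z$ be the relatively ample model of $\cL_z$ over $\A^1$. It is a normal test configuration for $(Y,L_z)$. By the intersection formula \cite[\S3]{BHJ}, if $z$ is not a node then
\[
D(z)=c(z)\,\DF(\cY_z)+\Gamma_z\cdot\cL_z^n/n!,\qquad c(z)>0,
\]
where $\DF$ is the usual Donaldson--Futaki invariant. Since $\omega_z$ is CSCK, the theorem of Berman--Darvas--Lu \cite{BDL} gives $\DF(\cY_z)\ge0$, with equality only if $\cY_z$ is a product. So $D\ge0$. Lemma~\ref{l:conc} and \eqref{slice} now give $\DF_{v,w}\ge0$.

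Suppose that $G>0$ on $(-1,1)\cap\Q$ and that $\DF_{v,w}=0$. Then the measure $Ge''$ vanishes. Between nodes $e''$ is continuous and vanishes at the rational points. At an interior node $G>0$, so $e''$ has no atom there. Hence \emph{$e$ is affine}. Moreover $D=0$ between nodes. So for rational $z$ between nodes, $\cY_z$ is a product and $\Gamma_z\cdot\cL_z^n=0$.

Let $z$ lie strictly between consecutive nodes $z'$ and $z''$. Then $\cL_z$ is a positive combination of the semiample divisors $\cL_{z'}$ and $\cL_{z''}$, so both descend to $\cY_z\cong Y\times\A^1$. Every line bundle on $Y\times\A^1$ is pulled back from $Y$. If $z'\ne\pm1$, the descended $\cL_{z'}$ is therefore relatively ample, and $\cY_{z'}=\cY_z$; likewise for $z''$. It follows that all the $\cY_z$ are one and the same product configuration $\cY'$, and that every $\cL_z$ descends to $\cY'$.

Let $E'$ be the central fibre of $\cY'$, and let $\bar L_z$ be the closure of $L_z\times\C^*$ in $\cY'$. The descended divisor is $\bar L_z+\psi_{E'}(z)E'$. Thus $e=\bar e+\psi_{E'}$, where $\bar e(z)$ is the mean weight of the $\C^*$-action on $Y$ for the linearization $\bar L_z$. This mean weight is the integral against $\mu$ of the corresponding holomorphy potential with respect to $\omega_z$. Both $\omega_z$ and the linearization are affine in $z$, so $\bar e$ is affine. Hence $\psi_{E'}$ is affine. Its slope is an integer, since $\Gamma_z\cdot\cL_z^n=0$ and $E'\cdot\cL_z^n=L_z^n>0$.

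Consequently $k\cL_{j/k}$ descends to $(k/r)\mathcal A+j\mathcal B$, for two fixed equivariant line bundles $\mathcal A,\mathcal B$ on $Y\times\A^1$. Both are pulled back from $Y$. By Lemma~\ref{l:model}(iii), $\cR\cong R[t]$ as a graded $\C[t]$-algebra, and the test configuration is a product.
\end{proof}

Theorem~\ref{A} is the case of the weights \eqref{weights}. Note that the configurations $\cX_\zeta$ are equivariant under any maximal torus containing $\beta$. So it makes no difference whether one tests on all compatible configurations or only on those equivariant under such a torus.

\section{Extremal and Einstein--Maxwell metrics on blown-up ruled surfaces}\label{s:surf}

\subsection{A stability criterion}
After blowing up, the proof of Lemma~\ref{l:conc} no longer applies. When $w$ is negative, we can replace $e$ by a concave majorant.

\begin{prop}\label{p:surf}
In the setting of Section~\ref{s:quot}, let $Y=C$ be a curve. If $w<0$ on $I$, and $G>0$ at all rational interior points, then $(M,L)$ is $(v,w)$-K-stable.
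\end{prop}

\begin{proof}
Let $E'\subset\cY$ be the proper transform of $C\times\{0\}$, and put $\psi=\psi_{E'}$. Then
\[
\cL_z=\varpi^*L_z+\psi(z)\cY_0-Z_z,
\]
with $Z_z$ exceptional. Hence $e=\psi+Z_z^2/(2V)\le\psi$, with equality only if $Z_z=0$. Write
\[
K_{\cY/\PP^1}+\Gamma_z=\varpi^*(K_C+B_z)+H_z,
\]
so that $H_z$ is supported on $\cY_0$. The pair $(C\times\PP^1,\,B_z\times\PP^1+C\times\{0\})$ is log canonical. So each component $E$ of $\cY_0$ has discrepancy at least $\ord_E(t)-1\ge0$ with respect to $B_z\times\PP^1$. Thus $H_z$ is effective, and its coefficient along $E'$ is $1-1/q_{E'}(z)$.

We have $D=H_z\cdot\cL_z-U(\psi-e)$. Using \eqref{parts} for both $e$ and $\psi$, we can rewrite \eqref{slice} as
\[
4\DF_{v,w}=-\int G\psi''-\int_IwV(\psi-e)+2\sum_\pm\big(vV(\psi-e)\big)(z_\pm)+2\int_Iv\,H_z\cdot\cL_z .
\]
All four terms are nonnegative. Suppose that they vanish. Then $\psi$ is affine, because its break points are rational. Next, $Z_z=0$. Finally $E'\cdot\cL_z=V>0$, so $\psi$ has integral slope. By Lemma~\ref{l:model}(iii), $\cR_{k,j}=t^{-k\psi(j/k)}R_{k,j}[t]$, which defines a product.
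\end{proof}

\subsection{The examples}
Consider, near $z_0=\sqrt2$, the following two sets of data:
\[
\begin{array}{llllll}
\text{(i)}&v=1,&u=1,&w=-z,&\ell_0=12z,&G_0=(z^2-2)^2;\\[2pt]
\text{(ii)}&v=z^{-3},&u=z^{-5},&w=-z^{-5},&\ell_0=48,&G_0=z^{-3}(z^2-2)^2.
\end{array}
\]
In both cases
\begin{equation}\label{G0}
G_0''=-8v-w\ell_0 .
\end{equation}
We shall adjust these local solutions so that the boundary conditions hold.

\begin{thm}\label{t:surf}
For either set of data there is a polarized surface as in Example~\ref{e:blow}, with $\sqrt2\in I\subset(0,\infty)$, which is $(v,w)$-K-stable and has no $(v,u)$-extremal metric in $2\pi c_1(L)$.
\end{thm}

\begin{proof}
We describe the construction to the right of $z_0$; to the left it is the mirror image. Take a rational $z_+=z_0+\varepsilon$ with $\varepsilon>0$ small. For small rational $\delta>0$ put
\[
\Psi_\delta(z)=-\tfrac12(z-z_++2\delta)_+-\tfrac12(z-z_++\delta)_+,
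\]
which is of type \eqref{type2}. Let $\chi_\delta$ be the indicator function of $[z_+-2\delta,z_+-\delta]$. A point of $C$ with this coefficient adds $\Psi_\delta$ to $V$ and $-\frac12\chi_\delta$ to $U$. Accordingly, let $g_\delta$ be the convex $C^1$ function which vanishes for $z\le z_+-2\delta$ and satisfies $g_\delta''=v\chi_\delta+w\Psi_\delta$. Set
\[
\begin{aligned}
(a_\delta,b_\delta)&=\big(g_\delta,\ g_\delta'-2v\Psi_\delta\big)(z_+),\\
(a,b)&=\big(G_0,\ G_0'+2v\ell_0\big)(z_+).
\end{aligned}
\]
These numbers are rational, since no logarithms arise in integrating $g_\delta''$ twice. As $\varepsilon,\delta\to0$ we have $\Psi_\delta(z_+)=-\frac32\delta$ and
\[
a_\delta\sim\tfrac32v(z_0)\delta^2,\qquad b_\delta\sim4v(z_0)\delta,\qquad b\to2(v\ell_0)(z_0),\qquad 0<a=O(\varepsilon^2).
\]
Put $\theta=a/b$, $\delta_1=\theta$ and $\delta_2=4\theta$. For small $\varepsilon$ we have $a_{\delta_1}/b_{\delta_1}<\theta<a_{\delta_2}/b_{\delta_2}$. So there are rational numbers $c_1,c_2>0$ with $(a,b)=\sum_ic_i(a_{\delta_i},b_{\delta_i})$. Define
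\[
\ell=\ell_0+\sum_ic_i\Psi_{\delta_i},\qquad G_1=G_0-\sum_ic_ig_{\delta_i}.
\]
By construction $G_1(z_+)=0$ and $G_1'(z_+)=-2(v\ell)(z_+)$.

We check positivity. Since $\sum c_i\delta_i\to\ell_0(z_0)/2$, we have $\ell(z_+)\to\ell_0(z_0)/4>0$. The modification takes place on $[z_+-8\theta,z_+]$, which does not contain $z_0$. On this interval, convexity gives
\[
\sum_ic_ig_{\delta_i}(z)\le a-\tfrac b8(z_+-z),
\]
whereas $G_0(z)\ge a-O(\varepsilon)(z_+-z)$. Hence $G_1>0$ on $(z_0,z_+)$.

Do the same on the left. This gives $z_-$ and two more terms $c_i\Psi_{\delta_i}$, and defines $\ell$ and $G_1$ on $I=[z_-,z_+]$. The function $\ell$ is concave and positive at both ends, so it is positive. Choose a positive integer $c$ such that the four numbers $cc_i$ are integers, and a curve $C$ of genus $2c+1$. Let $L_z$ have coefficient $c\ell_0(z)$ at one point of $C$, and coefficient $\Psi_{\delta_i}(z)$ at $cc_i$ further points for each $i$, all these points being distinct.

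Example~\ref{e:blow} yields a smooth polarized surface with $V=c\ell$ and $U=-c\,(4+\frac12\sum c_i\chi_{\delta_i})$. By \eqref{G0}, the function $G=cG_1$ solves \eqref{G} for the given $w$. Its only interior zero is $\sqrt2$, and the circle acts freely on that level. Propositions~\ref{p:surf} and~\ref{p:obs} complete the proof.
\end{proof}

Recall that $\beta$ is a maximal torus. So case (i) is Theorem~\ref{B}(i). In case (ii) the weights are those of \eqref{weights}, with $p=4$ and Killing potential $f=z$, and $A_1=0$. This is Theorem~\ref{B}(ii).

\begin{remark}\label{r:two}
If $n=1$, $v=1$ and $w$ is constant, then $G$ is piecewise cubic with rational coefficients and break points. An irrational zero of a nonnegative such function is a double root of a rational cubic, which must then vanish identically. So this construction cannot produce a surface violating the CSCK conjecture.
\end{remark}

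\section{K-polystable manifolds without CSCK metrics}\label{s:csck}

\subsection{The construction}
Let $m=n+1\ge3$. Let $C_1=C$ be a curve of genus $g_1=127$, and let $C_2,\dots,C_n$ be elliptic curves, so $g_i=1$ for $i\ge2$. Choose points $o_i\in C_i$, and disjoint reduced divisors $Q_1,Q_2$ on $C$, of degrees $16$ and $108$, which avoid $o_1$. On $Y=\prod C_i$ put, for $z\in I=[2,8]$,
\[
L_z=(21z+132)\,o_1-(5-z)_+Q_1-(z-6)_+Q_2+z\,o_2+o_3+\dots+o_n .
\]
The degrees of $L_z$ on the factors are the positive concave functions
\[
\ell_1=21z+132-16(5-z)_+-108(z-6)_+,\qquad\ell_2=z,\qquad\ell_3=\dots=\ell_n=1 .
\]
Let $(M,L)$ be the polarized manifold given by Example~\ref{e:blow}. We have $B_z=0$, $V=z\ell_1$ and $U=-252z$, and
\begin{equation}\label{ends}
V(2)=252\ne672=V(8).
\end{equation}
Take $u=v=1$ and $w=-\frac73$. Then the profile is
\[
G=\tfrac{49}{12}(z^2-4z-8)^2-\tfrac{28}9(5-z)_+^3(z+5)-21(z-6)_+^3(z+6).
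\]
Indeed,
\[
G''=z\big(49z-196-\tfrac{112}3(5-z)_+-252(z-6)_+\big)=z\big(\tfrac73\ell_1-504\big),
\]
and $G(2)=588-588=0$, $G(8)=2352-2352=0$, $G'(2)=504$, $G'(8)=-1344$.

The function $G$ has a double zero at $z_0=2+2\sqrt3\in(5,6)$, and no other interior zero. To see this, note that $G''/z$ is concave and positive at $z_0$. So on each side of $z_0$, moving outwards, $G$ is first strictly convex, hence positive, and then concave until it vanishes at the endpoint.

\begin{thm}\label{t:csck}
The manifold $(M,L)$ is K-polystable with respect to all normal ample test configurations, and $2\pi c_1(L)$ contains no extremal metric.
\end{thm}

The second assertion follows from Proposition~\ref{p:obs}. The rest of the paper proves the first. For an arbitrary test configuration, write the total weight on $R_k$ as $W(k)=b_0k^{m+1}+b_1k^m+O(k^{m-1})$. Since $w$ is constant, the usual Donaldson--Futaki invariant is a positive multiple of
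\[
\DF=\tfrac14wb_0-b_1 .
\]

\subsection{Linear series on a product of curves}
The specialization of a test configuration by $\beta$ need not be finitely generated, so Proposition~\ref{p:slice} is not available. We count sections using Harder--Narasimhan filtrations instead, following \cite{Chen}.

Define measures on $[0,\infty)$ and $[0,\infty)^n$ by
\[
\nu_i=g_i\delta_0+\mathrm{Leb}|_{[2g_i-1,\infty)},\qquad\nu=\nu_1\otimes\dots\otimes\nu_n .
\]
Note that $\nu_i-\mathrm{Leb}$ has compact support and total mass $1-g_i$. Let $\sL_i$ be line bundles on $C_i$ of degrees $d_i\ge2g_i$.

\begin{lemma}\label{l:HN}
To each subspace $\sS\subset\bigotimes_iH^0(C_i,\sL_i)$ one can attach a finite union of boxes $\Delta(\sS)\subset\prod_i[0,d_i]$ with the following properties.
\begin{enumerate}
\item[(a)] $\Delta(\sS)$ increases with $\sS$, is empty only for $\sS=0$, and is the full box for the full space. If $y\in\Delta(\sS)$ and $0\le y'\le y$ coordinatewise, then $y'\in\Delta(\sS)$.
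\item[(b)] $\Delta(\sS)+\Delta(\sS')\subset\Delta(\sS\sS')$, for the product defined by any nonzero maps $\sL_i\otimes\sL_i'\to\sL_i''$.
\item[(c)] $\dim\sS\le\nu(\Delta(\sS))$.
\item[(d)] If $\sS$ defines a birational map onto its image, then $\liminf_qq^{-n}\dim\sS^q\ge\vol\Delta(\sS)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on $n$, over an arbitrary extension field $K$ of $\C$. For $n=0$, let $\Delta(\sS)$ be a point if $\sS\ne0$, and empty otherwise. For $n\ge1$, put $H=\bigotimes_{i\ge2}H^0(\sL_i)$, and let $\cS\subset\sL_1\otimes H$ be the subsheaf on $C_1$ generated by $\sS$. Its Harder--Narasimhan slopes satisfy $d_1\ge\mu_1>\dots>\mu_l\ge0$. Let $\cS_y$ be the step of the filtration with slopes $\ge y$. After trivializing $\sL_1$ generically, its generic fibre is a subspace $\sS_y\subset H\otimes K(C_1)$. Define
\[
\Delta(\sS)=\{(y,y'):\ y\ge0,\ y'\in\Delta(\sS_y)\}.
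\]

Property (a) follows from the functoriality of the Harder--Narasimhan filtration. In characteristic zero, all slopes of $\cS_y\otimes\cS'_{\tilde y}$ are at least $y+\tilde y$. So $\sS_y\sS'_{\tilde y}\subset(\sS\sS')_{y+\tilde y}$, which gives (b).

A semistable bundle of rank $\rho$ and slope $\mu>2g_1-2$ has $h^0=\rho(\mu+1-g_1)$. If $0\le\mu\le2g_1-2$, twisting by an effective divisor to bring the slope into $(2g_1-2,2g_1-1]$ shows that $h^0\le\rho g_1$. In both cases $h^0\le\rho\,\nu_1([0,\mu])$. Therefore
\[
\dim\sS\le h^0(\cS)\le\int\dim\sS_y\,d\nu_1(y),
\]
and (c) follows by induction.

For (d), let $\sM$ be the moving part of $\sS\neq 0$ on a resolution of its base locus. If $\sS$ is birational, then $\dim\sS^q\sim\sM^nq^n/n!$. So it suffices to show, for every $\sS\ne0$, that
\[
\sM^n\ge n!\vol\Delta(\sS).
\]
We use Xiao's argument \cite{Xiao}. On a common resolution, the sheaves $\cS_{\mu_i}$ generate line bundles $\sM_1\le\dots\le\sM_l=\sM$. Put $\sM_{l+1}=\sM$ and $\mu_{l+1}=0$, and let $\mathsf f$ be the class of a fibre over $C_1$. A vector bundle on a curve, twisted by minus its least slope, is nef \cite[\S6.4]{Laz}. So each $\mathsf N_i=\sM_i-\mu_i\mathsf f$ is nef. Moreover $\mathsf N_{i+1}-\mathsf N_i-(\mu_i-\mu_{i+1})\mathsf f$ is effective. Hence
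\[
\mathsf N_{i+1}^n-\mathsf N_i^n\ge n(\mu_i-\mu_{i+1})\,\sM_i^{n-1}\cdot\mathsf f\ge n!\,(\mu_i-\mu_{i+1})\vol\Delta(\sS_{\mu_i}),
\]
by the induction hypothesis on the generic fibre. Summing over $i$ gives the claim.
\end{proof}

\subsection{A lower bound for the Donaldson--Futaki invariant}
Fix an arbitrary test configuration, normalized so that $\cF^0R=R$. Let $\eta$ be its Duistermaat--Heckman measure, that is, the weak limit of $k^{-m}\sum_\lambda\dim(\gr^\lambda R_k)\,\delta_{\lambda/k}$.

Let $\cF_+^\lambda R_{k,j}$ consist of the weight $j$ components of the elements of $\cF^\lambda R_k\cap\bigoplus_{i\ge j}R_{k,i}$. Define $\cF_-$ in the same way using $i\le j$. Both filtrations are multiplicative and graded by $j$, and $\dim\cF_\pm^\lambda R_k=\dim\cF^\lambda R_k$. So they have the same $W(k)$ and the same $\eta$ as $\cF$.

Let $\mathcal G$ be either $\cF_+$ or $\cF_-$; for real $\lambda$ put $\mathcal G^\lambda=\mathcal G^{\lceil\lambda\rceil}$. Consider the convex polytope
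\[
\Pi=\{(z,y):\ z\in I,\ 0\le y_i\le\ell_i(z)\},
\]
with slices $\Pi_z$ of volume $V(z)$. By Lemma~\ref{l:HN}(b), the quadruples $(k,j,y,\lambda)$ with $\lambda\ge0$ and $y\in\Delta(\mathcal G^\lambda R_{k,j})$ form a semigroup. The closure of the set of points $(j,y,\lambda)/k$ is therefore convex. It is the region under the graph of an upper semicontinuous concave function $\Phi:\Pi\to[0,\infty)$. Since $\Pi$ is a polytope, $\Phi$ is continuous \cite{GKR}. By Lemma~\ref{l:HN}(a), it is nonincreasing in each $y_i$. By definition,
\begin{equation}\label{Phi}
y\in\Delta(\mathcal G^\lambda R_{k,j})\quad\Longrightarrow\quad\lambda\le k\,\Phi(j/k,y/k).
\end{equation}

Let $e(z)$ be the mean of $\Phi$ over $\Pi_z$, and let $\bar e(z)$ be its mean over the face $\Pi_z\cap\{y_1=0\}$. Then $e\le\bar e$. Since $\ell_2,\dots,\ell_n$ are affine, the function
\[
\bar e(z)=\int_{[0,1]^{n-1}}\Phi\big(z,0,t_2\ell_2(z),\dots,t_n\ell_n(z)\big)\,dt
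\]
is concave on $I$. For the same reason $e$ is concave on each of $[2,5]$, $[5,6]$ and $[6,8]$. In particular $Ve$ is absolutely continuous.

\begin{prop}\label{p:est}
The measure $\eta$ is the push-forward of Lebesgue measure on $\Pi$ by $\Phi$. Moreover
\[
\DF\ge-\frac14\int G\,\bar e''+\rho,
\]
where $\rho\ge0$, and $\rho=0$ only if $\Phi$ is independent of $y$.
\end{prop}

\begin{proof}
\emph{Step 1: an upper bound for the weights.} Put $z=j/k$. By Lemma~\ref{l:HN}(c) and \eqref{Phi}, the total weight of $\mathcal G$ on $R_{k,j}$ is
\[
\sum_{\lambda\ge1}\dim\mathcal G^\lambda R_{k,j}\le\int_{k\Pi_z}\lfloor k\Phi(z,y/k)\rfloor\,d\nu(y).
\]
Write each $\nu_i$ as Lebesgue measure plus a compactly supported measure of mass $1-g_i$, and expand the product. Since $\Phi$ is uniformly continuous,
\[
\int_{k\Pi_z}k\Phi(z,y/k)\,d\nu=k^{n+1}(Ve)(z)+\tfrac12k^n(U\bar e)(z)+o(k^n)
\]
uniformly in $z$. Here we used that $1-g_i=0$ for $i\ge2$, and that $(1-g_1)z=U/2$. For an absolutely continuous function, the trapezoidal sum equals $k$ times the integral plus $o(1)$. Summing over $j$, we obtain
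\begin{equation}\label{upper}
W(k)\le k^{m+1}\int_IVe+k^m\Big(\frac12\sum_\pm(Ve)(z_\pm)+\frac12\int_IU\bar e-\rho\Big)+o(k^m),
\end{equation}
where
\[
\rho=\liminf_kk^{-m}\sum_j\int_{k\Pi_{j/k}}\{k\Phi(j/k,y/k)\}\,d\nu(y)\ge0 .
\]

Suppose that $\Phi$ depends on $y$. Then $\partial\Phi/\partial y_i=-c<0$ for some $i$, at some interior point of differentiability. By concavity, all difference quotients in the direction $y_i$ lie in $[-2c,-c/2]$ on a small box around that point. On every segment of the box in that direction, $\{k\Phi\}\ge\frac12$ on a set whose length is bounded below for large $k$. On the box dilated by $k$, the measure $\nu$ is Lebesgue measure. Hence $\rho>0$.

\emph{Step 2: the leading term.} Fix $z\in(2,8)$, $\lambda>0$, and integers $j_k$ with $j_k/k\to z$. We claim that
\begin{equation}\label{lower}
\liminf_kk^{-n}\dim\mathcal G^{k\lambda}R_{k,j_k}\ge\vol\{y:\Phi(z,y)>\lambda\}.
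\end{equation}
We use the following observation twice. Given $\varepsilon>0$, if $j_1/k_1$ is close enough to $z$, then for all large $k$
\begin{equation}\label{div}
(k,j_k)=q(k_1,j_1)+(k',j'),\qquad qk_1\ge(1-\varepsilon)k,\quad 2k'<j'<8k'.
\end{equation}
Indeed, one can take $q=\lceil(1-\varepsilon)k/k_1\rceil$. For $\sS\subset\mathcal G^{\lambda_1}R_{k_1,j_1}$ we then have $\sS^qR_{k',j'}\subset\mathcal G^{q\lambda_1}R_{k,j_k}$.

Let $y$ be an interior point of $\Pi_z$ with $\Phi(z,y)>\lambda$. Choose $\tilde y$, strictly larger than $y$ in every coordinate, with $\Phi(z,\tilde y)>\lambda$. Approximate $(z,\tilde y,\Phi(z,\tilde y))$ by a normalized element of the semigroup. Then \eqref{div} and Lemma~\ref{l:HN}(a),(b) show that $ky\in\Delta(\mathcal G^{k\lambda}R_{k,j_k})$ for all large $k$. By Fatou's lemma,
\begin{equation}\label{lowerD}
\liminf_kk^{-n}\vol\Delta(\mathcal G^{k\lambda}R_{k,j_k})\ge\vol\{y:\Phi(z,y)>\lambda\}.
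\end{equation}

Next take $\lambda'>\lambda$ with $\{\Phi(z,\cdot)>\lambda'\}$ nonempty; if there is none, \eqref{lower} is trivial. For large $k_2$, put
\[
\sS=\mathcal G^{k_2\lambda'}R_{k_2,j_{k_2}}\cdot R_{r,5r}.
\]
This series is birational, because $R_{r,5r}$ is very ample on $Y$. Apply Lemma~\ref{l:HN}(d) and \eqref{div} with $k_1=k_2+r$. For small $\varepsilon$ and large $k_2$, the left side of \eqref{lower} is at least $(1-\varepsilon)^nk_1^{-n}\vol\Delta(\sS)$. Now let $k_2\to\infty$, using \eqref{lowerD} for $\lambda'$, and then let $\varepsilon\to0$ and $\lambda'\to\lambda$. This proves \eqref{lower}.

Integrating \eqref{lower} in $z$ gives $\eta([\lambda,\infty))\ge\vol\{\Phi>\lambda\}$ for all $\lambda>0$. On the other hand, \eqref{upper} gives
\[
\int_0^\infty\eta([\lambda,\infty))\,d\lambda=b_0\le\int_\Pi\Phi .
\]
So equality holds for almost every $\lambda$. The two measures also have the same total mass. Hence $\eta=\Phi_*\mathrm{Leb}$ and $b_0=\int_IVe$.

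\emph{Step 3.} Now \eqref{upper} bounds $b_1$ from above. Using $w<0$ and $e\le\bar e$, we get
\[
\begin{aligned}
4\DF&\ge\int_IwVe-2\int_IU\bar e-2\sum_\pm(Ve)(z_\pm)+4\rho\\
&\ge\int_I(wV-2U)\bar e-2\sum_\pm(V\bar e)(z_\pm)+4\rho .
\end{aligned}
\]
The proposition follows from \eqref{parts}.
\end{proof}

Since $G\ge0$ and $\bar e$ is concave, $(M,L)$ is K-semistable.

\subsection{The case of equality}\label{s:eq}
Suppose that $\DF=0$. By Proposition~\ref{p:est}, the functions $\Phi$ attached to $\cF_\pm$ are concave functions $e_\pm(z)$ of $z$ alone. Each is affine on $[2,z_0]$ and on $[z_0,8]$, and
\begin{equation}\label{law}
\eta=(e_+)_*(V\,dz)=(e_-)_*(V\,dz).
\end{equation}

\emph{Step 1: $e_+$ and $e_-$ are affine.} The distribution function of $\eta$ is piecewise polynomial, with rational coefficients and rational break points. Indeed, present a Veronese subring of $\gr\cF$ as a quotient of a bigraded polynomial ring, and pass to an initial monomial ideal. This does not change the bigraded Hilbert function. It exhibits $\eta$ as a rational combination of images of Lebesgue measure on the standard $m$-simplex, under affine functions with rational values at the vertices.

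Suppose that $e=e_\pm$ has a corner at $z_0$. Put $t_0=e(z_0)$ and $t_1=\min e<t_0$. The distribution function is not smooth at $t_0$. In fact, if one of the two slopes of $e$ vanishes, then $\eta$ has an atom there, and otherwise the density of $\eta$ jumps. So $t_0$ is rational. So is the endpoint $t_1$ of the support, and so is the limit $\gamma$ of the density at $t_1$ from the right.

The minimum of $e$ is attained at $2$, at $8$, or at both. Accordingly, $\gamma\,(t_0-t_1)$ equals
\[
V(2)(z_0-2),\qquad V(8)(8-z_0),\qquad\text{or}\qquad V(2)(z_0-2)+V(8)(8-z_0).
\]
By \eqref{ends}, all three numbers are irrational. This contradiction shows that $e_\pm(z)=\alpha_\pm z+c_\pm$. The coefficients are rational, since the endpoints of the support of $\eta$ are.

\emph{Step 2: comparison with a product.} By \eqref{law}, $|\alpha_+|=|\alpha_-|$. If $\alpha_+<0<\alpha_-$, then comparing the densities at the lower end of the support gives $V(8)=V(2)$, contrary to \eqref{ends}. So $\alpha_+\ge0$ or $\alpha_-\le0$. The two cases are symmetric. We assume the first, and drop the subscript from $\alpha_+$ and $c_+$.

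Let $0\ne s\in\cF^\lambda R_k$, and let $j$ be the lowest weight occurring in $s$. Then $\cF_+^\lambda R_{k,j}\ne0$, so \eqref{Phi} gives $\lambda\le\alpha j+ck$. As $\alpha\ge0$, the same inequality holds for every weight occurring in $s$. Therefore $\cF\subset\cF'$, where $\cF'$ gives $R_{k,j}$ the weight $\lfloor\alpha j+ck\rfloor$. Writing $W'(k)$ for the total weight of $\cF'$, we have
\[
W(k)\le W'(k)\le W''(k):=\sum_j(\alpha j+ck)N(k,j).
\]
By \eqref{law}, $W$ and $W''$ have the same leading coefficient $b_0$. By \eqref{Nexp} and \eqref{parts}, the coefficient of $k^m$ in $W''$ is $\frac14wb_0$. This equals $b_1$, because $\DF=0$. Hence
\begin{equation}\label{defect}
W''(k)-W(k)=O(k^{m-1}).
\end{equation}
Now $W''-W'=\sum_j\{\alpha j\}N(k,j)$ is of order $k^m$ unless $\alpha\in\Z$. So $\alpha\in\Z$, and $\cF'$ is the filtration of a product configuration.

\emph{Step 3: the filtrations coincide.} The inclusion $\cF\subset\cF'$ induces a ring homomorphism $\gr\cF\to\gr\cF'$; let $J$ be its kernel. Choose a basis of $R_k$ adapted to both filtrations. Then $\dim J_k$ is the number of basis vectors whose two weights differ. By \eqref{defect},
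\[
\dim J_k\le W'(k)-W(k)=O(k^{m-1}).
\]
Thus $J$ defines an ideal sheaf on the central fibre $\cX_0$ whose support has dimension less than $m$. But $\cX_0$ is a Cartier divisor in the normal variety $\cX$, so it has pure dimension $m$ and no embedded components. The ideal sheaf is therefore zero, and $J_k=0$ for large $k$. Hence $\cF=\cF'$ in all large degrees, and $(\cX,\cL)$ is a product. This completes the proof of Theorem~\ref{t:csck}.\qed

\end{document}
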